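\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,url}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Si}{Si}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Sharp bounds in the subspace perturbation problem]
{Angle-free distance ratios and sharp bounds\\
 in the subspace perturbation problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Spectral subspaces, maximal angle, interlacing spectra,
off-diagonal perturbations. \hfill December 2026}

\begin{abstract}
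The rotation of a spectral subspace of a self-adjoint operator under a
perturbation $V$ depends on the distance $d$ between the selected part of
the spectrum and the rest. The two parts stay separated if $\|V\|<d/2$.
The subspace perturbation problem of Kostrykin, Makarov and Motovilov asks
whether the maximal angle of the rotation is then less than $\pi/2$,
however the parts interlace. This was known for $\|V\|<0.4548\,d$, by
adding up angle bounds along a path of perturbations. In the spirit of the
angle-free analysis of restarted block eigensolvers by Zhou, Knyazev and
Neymeyr, we replace the angle by a product of distance ratios that is
monotone along a whole path. This answers the question affirmatively. A
comparison of sign changes then gives the bound $\pi\|V\|/(2d)$ for the
angle, which is sharp for every ratio $\|V\|/d<1/2$. By skipping every
second spectral gap, we also settle the problem for off-diagonal
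perturbations, up to the optimal threshold $\sqrt3\,d/2$.
\end{abstract}

\maketitle

\section{Introduction}

A basic question in numerical linear algebra and operator theory is how
far an invariant subspace of a self-adjoint operator can turn when the
operator is perturbed. If the associated part of the spectrum lies on one
side of the remaining part, or within a single gap of it, the theorems of
Davis and Kahan \cite{dk} give sharp answers. The two parts may also
interlace, for instance when several eigenvalue clusters are picked from
the interior of the spectrum. In this case the known bounds lose all
information before any spectral gap can close.

The strongest of these bounds divide the perturbation into steps and add
up the angles of the steps. Each step has to be charged for a worst-case
rotation and for a worst-case loss of the gap. A comparable obstacle arises
for restarted block eigensolvers, where angle-dependent bounds for single
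steps cannot be chained without overestimation. Zhou, Knyazev and Neymeyr
\cite{zkn} address it by working with distance ratios in place of angles.
We also take an angle-free approach to the perturbation problem and obtain the full
range of admissible perturbations.

\subsection{The subspace perturbation problem}

Let $A$ and $V$ be self-adjoint operators on a complex Hilbert space. All
operators are bounded unless stated otherwise; unbounded $A$ is treated in
Subsection \ref{ss:unb}. We write $E_A(\cdot)$ for the spectral measure of
$A$ and $\OO_r(S)$ for the open $r$-neighborhood of a set $S\subset\R$.
Suppose that the spectrum consists of two nonempty parts,
\begin{equation}\label{split}
 \spec(A)=\sigma\cup\Sigma,\qquad d=\dist(\sigma,\Sigma)>0,
\end{equation}
and define
\begin{equation}\label{theta}
 P=E_A(\sigma),\qquad Q=E_{A+V}\big(\OO_{d/2}(\sigma)\big),\qquad
 \theta=\arcsin\|P-Q\|.
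\end{equation}
Thus $\theta$ is the maximal angle between the unperturbed and the
perturbed subspace. The inequality $\theta<\pi/2$ means that the range of
$Q$ is the graph of a bounded operator over the range of $P$.

The spectrum of $A+V$ lies within the distance $\|V\|$ from $\spec(A)$. It
therefore has two separated parts if $\|V\|<d/2$. Kostrykin, Makarov and
Motovilov \cite{kmm1} raised the following question.

\smallskip\noindent
\textbf{Problem I.} Does $\|V\|<d/2$ imply $\theta<\pi/2$?
\smallskip

The perturbation is called off-diagonal if $PVP=P^\perp VP^\perp=0$, where
$P^\perp=I-P$. For such $V$ it is shown in \cite{kmm2} that
\begin{equation}\label{encl}
 \dist\big(\mu,\spec(A)\big)\le\sqrt{\|V\|^2+d^2/4}-d/2
 \quad\mbox{for all }\mu\in\spec(A+V).
\end{equation}
The right-hand side is less than $d/2$ precisely if $\|V\|<\sqrt3\,d/2$.
This leads to a second question, which goes back to \cite{kmm2}.

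\smallskip\noindent
\textbf{Problem II.} Does $\|V\|<\sqrt3\,d/2$ imply $\theta<\pi/2$ for
off-diagonal $V$?
\smallskip

Neither threshold can be enlarged; see Subsection \ref{ss:ex2}.

\subsection{Angle-dependent bounds}

If the convex hull of one part in \eqref{split} does not meet the other
part, then $\theta\le\frac12\arcsin(2\|V\|/d)$ holds for $\|V\|<d/2$; see
\cite{dk,s14}. For arbitrary Borel sets $S,T$ and self-adjoint $A,B$, the
basic tool is the inequality
\begin{equation}\label{bdm}
 \|E_A(S)E_B(T)\|\le\frac{\pi}{2}\,\frac{\|A-B\|}{\dist(S,T)}
\end{equation}
of Bhatia, Davis and McIntosh \cite{bdm}. Its constant stems from Bohr's
inequality in Fourier analysis and is optimal by McEachin \cite{mc}.
Applying \eqref{bdm} once gives $\theta<\pi/2$ for $\|V\|<2d/(2+\pi)$
\cite{kmm1}. Its double angle variant \cite{am,s14} reads
\begin{equation}\label{sin2}
 \theta\le\tfrac12\arcsin\big(\pi\|V\|/d\big)
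 \quad\mbox{for}\quad \|V\|\le d/\pi .
\end{equation}

Larger perturbations have been reached along the path $A+tV$,
$0\le t\le1$. Makarov and Seelmann \cite{ms} integrate an infinitesimal
bound. Albeverio and Motovilov \cite{am} use finitely many steps of the
form \eqref{sin2}, and Seelmann \cite{s18,s16} optimizes the steps. The
following constants $c$ are obtained such that $\|V\|<cd$ implies
$\theta<\pi/2$. We know of no later improvement.
\begin{center}
\smallskip
\begin{tabular}{lcc}
\hline
 & general $V$ & off-diagonal $V$\\
\hline
Kostrykin, Makarov, Motovilov \cite{kmm1,kmm2} & $0.3889$ & $0.5032$\\
Makarov, Seelmann \cite{ms} & $0.4323$ & $0.6759$\\
Albeverio, Motovilov \cite{am} & $0.4541$ & \\
Seelmann \cite{s18,s16} & $0.4548$ & $0.6940$\\
Theorems \ref{thm:sharp} and \ref{thm:off} (optimal) & $1/2$ & $\sqrt3/2$\\
\hline
\end{tabular}
\end{center}

\subsection{Angle-free bounds for block iterations}

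Consider a subspace iteration with block size $p$ for a Hermitian matrix
with eigenvalues $\la_1\ge\la_2\ge\cdots$. Knyazev \cite{k87} measures the
error of the smallest Ritz value $\eta$ by the distance ratio
\begin{equation}\label{ratio}
 (\la_p-\eta)/(\eta-\la_{p+1}).
\end{equation}
Zhou, Knyazev and Neymeyr \cite{zkn} extend this to all Ritz values. Their
analysis rests on two principles. First, monotonicity of Rayleigh quotients
gives bounds with the same kind of ratio on both sides, and such bounds can
be repeated. Second, one can pass to a partial problem in which
intermediate eigenvalues are skipped, so that a wider gap between
nonconsecutive eigenvalues enters the bound.

Our argument has analogues of these two principles, although no theorem of \cite{zkn} is
needed below. The ratio \eqref{ratio} corresponds to a product of such ratios,
with one zero or pole in each gap between $\sigma$ and $\Sigma$. The
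partial problems are formed by skipping every second gap.

\subsection{Aim and outline}

Our aim is to solve Problems I and II and to determine the best bound for
$\theta$ in Problem I. Section 2 introduces the product of distance ratios
and the other auxiliary arguments. In Section 3, Theorem \ref{thm:ratio}
answers Problem I with the bound $\tan\theta\le2\|V\|/d$. It also covers
perturbations whose size varies along the spectrum. Theorem \ref{thm:sin}
shows that the left-hand side of \eqref{bdm} can be replaced by its
arcsine. Together they give the sharp bound
\[\theta\le\frac{\pi}{2}\,\frac{\|V\|}{d}
 \quad\mbox{for}\quad \|V\|<d/2\]
in Theorem \ref{thm:sharp}. Theorem \ref{thm:off} answers Problem II with
\[\theta\le\frac{\pi}{2}\sqrt{\frac14+\frac{\|V\|^2}{d^2}}
 \quad\mbox{for off-diagonal $V$ with}\quad \|V\|<\sqrt3\,d/2 .\]

Section 4 contains applications to unbounded operators, to semidefinite and
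relative perturbations, to Ritz subspaces and to normal matrices. The
examples in Section 5 establish sharpness. The proofs of the lemmas are
collected in Section 6 (Appendix).

\section{Preliminaries}

Inner products are linear in the first argument, and inequalities between
self-adjoint operators refer to their quadratic forms. For unit vectors we
set
\[\angle(x,y)=\arccos\re\langle x,y\rangle
 =2\arcsin\big(\|x-y\|/2\big).\]
This is the geodesic distance on the unit sphere, so it satisfies the
triangle inequality.

\subsection{Angles between involutions}

It is convenient to replace orthogonal projections by self-adjoint
involutions.

\begin{lemma}\label{lm:inv}
For orthogonal projections $P,Q$, let $J=2P-I$, $K=2Q-I$ and
\[\vartheta(J,K)=\arcsin\big(\|J-K\|/2\big)=\arcsin\|P-Q\|.\]

(a) It holds that
$2\vartheta(J,K)=\max\{|\arg\zeta|:\zeta\in\spec(JK)\}$.

(b) If $\vartheta(J,K)\le\pi/4$, then
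$\sin2\vartheta(J,K)=\|P^\perp KP\|$.

(c) If $J=J^+J^-$ and $K=K^+K^-$ with self-adjoint involutions
$J^\pm,K^\pm$, then
$\vartheta(J,K)\le\vartheta(J^+,K^+)+\vartheta(J^-,K^-)$.
\end{lemma}
\noindent\textit{Proof.} $\to$ Subsection \ref{pr1}.

The next lemma converts operator inequalities into an angle bound. It
concerns a single gap and is a known type of argument; cf.~the use of polar
decompositions by Motovilov and Selin \cite{mos} and the relative
$\tan2\Theta$ theorem in \cite{gkmv}.

\begin{lemma}\label{lm:sector}
Let $C,N$ be self-adjoint, let $C$ be invertible, and assume
$-\tau|C|\le N-C\le\tau|C|$ with $0\le\tau<1$. Then $N$ is invertible, and
\[2\vartheta(\sign C,\sign N)\le\arcsin\tau.\]
\end{lemma}
\noindent\textit{Proof.} $\to$ Subsection \ref{pr2}.

\subsection{Products of distance ratios}

For a finite set $\CC=\{c_1<\cdots<c_\nu\}\subset\R$ and
$z\in\R\setminus\CC$, define
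\begin{equation}\label{m}
 m(z)=\frac{c_2-z}{c_1-z}\cdot\frac{c_4-z}{c_3-z}\cdots
 =\prod_{j=1}^{\nu}(c_j-z)^{(-1)^j},
 \qquad s_{\CC}(z)=\sign m(z).
\end{equation}
For two points, $-m$ is the ratio \eqref{ratio}. The function
$s_{\CC}(z)=\prod_{c\in\CC}\sign(c-z)$ changes sign exactly at the points of
$\CC$, and it equals $1$ if $\CC$ is empty.

\begin{lemma}\label{lm:ratio}
Let $\CC$ be finite and nonempty.

(a) Let $B_0\le B_1$ be self-adjoint, and assume that no operator
$B_t=(1-t)B_0+tB_1$ with $0\le t\le1$ has spectrum in $\CC$. Then
$m(B_0)\le m(B_1)$.

(b) Let $\la\in\R\setminus\CC$, $0\le\kappa<1$ and
$b=\kappa\dist(\la,\CC)$. Then $m(\la\pm b)$ both have the sign
$s_{\CC}(\la)$, and
\[0\le m(\la+b)-m(\la-b)
 \le\frac{2\kappa}{1+\kappa^2}\,\big|m(\la+b)+m(\la-b)\big|.\]
\end{lemma}
\noindent\textit{Proof.} $\to$ Subsection \ref{pr3}.

\begin{remark}
Statement (a) is our repeatable bound. It relies on the monotonicity of
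resolvents, as in L\"owner's theory \cite{lo}, but the spectrum may lie
between the poles of $m$. The bound does not deteriorate with the number of
gaps, or as the gaps shrink along the path.
\end{remark}

\subsection{Skipping gaps}

In the setting \eqref{split}, a bounded component of $\R\setminus\spec(A)$
is called a \emph{separating gap} if one of its endpoints belongs to
$\sigma$ and the other to $\Sigma$. Such gaps are of two alternating types.
Shifting $\sigma$ and $\Sigma$ in opposite directions widens the gaps of
one type, while those of the other type are given up.

\begin{lemma}\label{lm:skip}
With \eqref{split} and \eqref{theta}, let $\CC^+$ and $\CC^-$ consist of the
midpoints of the separating gaps whose right and left endpoint,
respectively, belongs to $\sigma$. Set $\CC=\CC^+\cup\CC^-$ and $J=2P-I$.

(a) The set $\CC$ is finite and nonempty, and $\dist(\spec(A),\CC)\ge d/2$.
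If $\spec(A+V)\subset\OO_{d/2}(\spec(A))$, then
$\theta=\vartheta\big(s_{\CC}(A),s_{\CC}(A+V)\big)$.

(b) The operators $A^\pm=A\pm\frac d2J$ fulfill
\[\dist\big(\spec(A^\pm),\CC^\pm\big)\ge d,\qquad
 s_{\CC^\pm}(A^\pm)=s_{\CC^\pm}(A).\]
\end{lemma}
\noindent\textit{Proof.} $\to$ Subsection \ref{pr4}.

\subsection{Counting sign changes}

The sharp constant requires a nonlinear form of Bohr's inequality, in which
the frequency condition is imposed on $\sin\varphi$ and the Lipschitz
condition on $\varphi$. We use the classical Sturm--Hurwitz count of sign
changes; cf.~H\"ormander's proof of Bohr's inequality \cite{h}. The
additional observation is that this count is unaffected by a strictly
increasing change of the dependent variable.

\begin{lemma}\label{lm:bohr}
Let $\varphi:\R\to[-\pi/2,\pi/2]$ be $2\pi$-periodic with Lipschitz
constant $L$, and let $n$ be a positive integer. If $\sin\varphi$ is
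orthogonal on $[0,2\pi]$ to all trigonometric polynomials of degree less
than $n$, then $\varphi(0)\le\pi L/(2n)$.
\end{lemma}
\noindent\textit{Proof.} $\to$ Subsection \ref{pr5}.

\section{Main results}

We first derive a bound from the distance ratios, then sharpen it for
perturbations measured by their norm, and finally apply the sharp bound to
the two partial problems from Lemma \ref{lm:skip}.

\subsection{Bound depending on distance ratios}

The perturbation in the following theorem is measured against the local
distance from the spectrum to the set $\CC$.

\begin{theorem}\label{thm:ratio}
Let $A,V$ be self-adjoint, and let $\CC\subset\R\setminus\spec(A)$ be finite
and nonempty. Denote by $D$ the function $\dist(\cdot,\CC)$ applied to $A$,
and assume
\[-\kappa D\le V\le\kappa D\quad\mbox{with}\quad 0\le\kappa<1.\]
Then $A+V$ has no spectrum in $\CC$. Moreover,
\begin{equation}\label{sandwich}
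 m(A-\kappa D)\le m(A+V)\le m(A+\kappa D),
\end{equation}
\begin{equation}\label{tan}
 \vartheta\big(s_{\CC}(A),s_{\CC}(A+V)\big)\le\arctan\kappa<\pi/4.
\end{equation}
\end{theorem}
\begin{proof}
Let $W$ be self-adjoint with $-\kappa D\le W\le\kappa D$, and let $c\in\CC$.
Since $D\le|A-cI|$, Lemma \ref{lm:sector} applies to $C=A-cI$, $N=C+W$ and
$\tau=\kappa$. Hence $A+W$ has no spectrum in $\CC$. The set of these $W$ is
convex and contains $V$ and $\pm\kappa D$. Thus Lemma \ref{lm:ratio} (a)
applies to the segments from $A-\kappa D$ to $A+V$ and from $A+V$ to
$A+\kappa D$, and gives \eqref{sandwich}.

The operators $M_\pm=m(A\pm\kappa D)$ are continuous functions of $A$. Now
let
\[C=\tfrac12(M_++M_-),\qquad R=\tfrac12(M_+-M_-),\qquad
 \tau=2\kappa/(1+\kappa^2).\]
Lemma \ref{lm:ratio} (b) shows that $C$ is invertible,
$\sign C=s_{\CC}(A)$, and $0\le R\le\tau|C|$. According to
\eqref{sandwich}, the operator $N=m(A+V)$ fulfills $-R\le N-C\le R$, and its
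sign is $s_{\CC}(A+V)$. Lemma \ref{lm:sector} now implies \eqref{tan}, because
$\arcsin\tau=2\arctan\kappa$.
\end{proof}

Theorem \ref{thm:ratio} already answers Problem I. For the set $\CC$ from
Lemma \ref{lm:skip} we have $D\ge\frac d2I$, so that $\kappa=2\|V\|/d$ is
admissible and $\tan\theta\le2\|V\|/d<1$. The angle enters this argument only
once, after \eqref{sandwich} has been carried along the entire path.

\subsection{Sharp bound for general perturbations}

We next strengthen \eqref{bdm}. As in \cite{bdm}, we compare the unitary
groups generated by the two operators. In addition, we use that their
orbits stay on the unit sphere.

\begin{theorem}\label{thm:sin}
Let $A,B$ be self-adjoint, and let $S,T\subset\R$ be Borel sets with
$\dist(S,T)\ge\delta>0$. Then
\begin{equation}\label{arcsin}
 \arcsin\|E_A(S)E_B(T)\|\le\frac{\pi}{2}\,\frac{\|A-B\|}{\delta}.
\end{equation}
\end{theorem}
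\begin{proof}
It suffices to bound $\arcsin\re\langle x,y\rangle$ for unit vectors
$x=E_B(T)x$ and $y=E_A(S)y$. For an integer $\ell\ge1/\delta$, the operators
$A_\ell=\lfloor\ell A\rfloor$ and $B_\ell=\lfloor\ell B\rfloor$ have finite
spectra in $\Z$. Both $\ell A-A_\ell$ and $\ell B-B_\ell$ lie between $0$ and
$I$, so that
\[\|A_\ell-B_\ell\|\le L\quad\mbox{for}\quad L=\ell\|A-B\|+1.\]
The curve $z(t)=e^{-itA_\ell}e^{itB_\ell}x$ on the unit sphere is
$2\pi$-periodic, and its speed is
$\|(B_\ell-A_\ell)e^{itB_\ell}x\|\le L$. By the triangle inequality,
\[\varphi(t)=\arcsin\re\langle z(t),y\rangle=\pi/2-\angle(z(t),y)\]
has the Lipschitz constant $L$. Furthermore,
\[\sin\varphi(t)=\re\sum_{j,k}e^{i(k-j)t}
 \big\langle E_{B_\ell}(\{k\})x,\,E_{A_\ell}(\{j\})y\big\rangle .\]
A term of this finite sum vanishes unless $k=\lfloor\ell\mu\rfloor$ and
$j=\lfloor\ell\la\rfloor$ for some $\mu\in T$ and $\la\in S$. In that case
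the integer $|k-j|$ exceeds $\ell\delta-1$ and is thus at least
$n=\lfloor\ell\delta\rfloor$. Lemma \ref{lm:bohr} yields
\[\arcsin\re\langle x,y\rangle=\varphi(0)
 \le\frac{\pi}{2}\,\frac{\ell\|A-B\|+1}{\lfloor\ell\delta\rfloor}.\]
Letting $\ell\to\infty$ proves \eqref{arcsin}.
\end{proof}

Applying \eqref{arcsin} to $A$ and a reflected copy of $A$, as in
\cite{dk,s14}, bounds the sine of the double angle. Theorem \ref{thm:ratio}
ensures that this determines a bound for the angle itself.

\begin{theorem}\label{thm:sharp}
Let $A,V$ be self-adjoint.

(a) If $\CC\subset\R$ is finite and $\|V\|<r\le\dist(\spec(A),\CC)$, then
\[\vartheta\big(s_{\CC}(A),s_{\CC}(A+V)\big)
 \le\frac{\pi}{4}\,\frac{\|V\|}{r}.\]

(b) With \eqref{split} and \eqref{theta}, the condition $\|V\|<d/2$ implies
\begin{equation}\label{sharp}
 \theta\le\frac{\pi}{2}\,\frac{\|V\|}{d}<\frac{\pi}{4}.
\end{equation}
\end{theorem}
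\begin{proof}
(a) We may assume that $\CC$ is nonempty. Let $J=s_{\CC}(A)$,
$K=s_{\CC}(A+V)$ and $\vartheta=\vartheta(J,K)$. Theorem \ref{thm:ratio} with
$\kappa=\|V\|/r$ shows that $K$ is well defined and that $\vartheta<\pi/4$.

Denote by $S_\pm$ the set of points of $\spec(A)$ at which $s_{\CC}=\pm1$, and
let $P_\pm=E_A(S_\pm)$. Between a point of $S_+$ and a point of $S_-$ there
is a point of $\CC$, so that $\dist(S_+,S_-)\ge2r$. Since $K$ commutes with
$A+V$, the operator $B=KAK$ fulfills
\[B-A=V-KVK,\qquad \|B-A\|\le2\|V\|,\qquad E_B(S_+)=KP_+K.\]
Lemma \ref{lm:inv} (b) and Theorem \ref{thm:sin} now give
\[2\vartheta=\arcsin\|P_-KP_+\|=\arcsin\|E_A(S_-)E_B(S_+)\|
 \le\frac{\pi}{2}\,\frac{2\|V\|}{2r}.\]

(b) This follows from (a) and Lemma \ref{lm:skip} (a) with $r=d/2$.
\end{proof}

Subsection \ref{ss:ex1} shows that \eqref{sharp} cannot be improved for any
value of $\|V\|/d$, even for matrices and off-diagonal perturbations.

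\subsection{Bound for off-diagonal perturbations}

For $\|V\|\ge d/2$, Theorem \ref{thm:sharp} is no longer applicable to all
separating gaps at once. We apply it to each type of gap separately. The
shift from Lemma \ref{lm:skip} doubles the available distance, whereas it
adds only in quadrature to the norm of an off-diagonal perturbation.

\begin{theorem}\label{thm:off}
With \eqref{split} and \eqref{theta}, let $V$ be off-diagonal with
$\|V\|<\sqrt3\,d/2$. Then
\begin{equation}\label{off}
 \theta\le\frac{\pi}{2}\sqrt{\frac14+\frac{\|V\|^2}{d^2}}<\frac{\pi}{2}.
\end{equation}
\end{theorem}
\begin{proof}
We use the notation of Lemma \ref{lm:skip} and set $B=A+V$. By
\eqref{encl}, the spectrum of $B$ lies in $\OO_{d/2}(\spec(A))$, so that
$\theta=\vartheta(s_{\CC}(A),s_{\CC}(B))$.

Write $B=A^\pm+V^\pm$ with $V^\pm=V\mp\frac d2J$. Since $V$ is off-diagonal,
we have $JV+VJ=0$ and thus $(V^\pm)^2=V^2+\frac{d^2}{4}I$. Consequently,
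\[\|V^\pm\|=\rho d\quad\mbox{with}\quad
 \rho=\sqrt{1/4+\|V\|^2/d^2}<1.\]
By Lemma \ref{lm:skip} (b), Theorem \ref{thm:sharp} (a) applies to $A^\pm$,
$V^\pm$, $\CC^\pm$ and $r=d$. It gives
\[\vartheta\big(s_{\CC^\pm}(A),s_{\CC^\pm}(B)\big)
 =\vartheta\big(s_{\CC^\pm}(A^\pm),s_{\CC^\pm}(A^\pm+V^\pm)\big)
 \le\pi\rho/4.\]
Finally, $s_{\CC}=s_{\CC^+}s_{\CC^-}$, and Lemma \ref{lm:inv} (c) implies
$\theta\le\pi\rho/2$.
\end{proof}

\begin{remark}
Problem II can also be answered by distance ratios and skipping alone.
Using Theorem \ref{thm:ratio} in place of Theorem \ref{thm:sharp} in this
proof yields $\theta\le2\arctan\rho<\pi/2$.
\end{remark}

\section{Applications}

\subsection{Unbounded operators}\label{ss:unb}

The bounds do not depend on $\|A\|$ or on the number of gaps, and can
therefore be extended by truncation. We use the following standard facts
\cite[Theorems VIII.20, VIII.24, VIII.25]{rs}. Let $B_n$ and $B$ be
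self-adjoint with $B_nx\to Bx$ for all $x$ in the domain of $B$. Then
$g(B_n)\to g(B)$ strongly for each bounded continuous function $g$, and a
closed set that contains all $\spec(B_n)$ also contains $\spec(B)$.

\begin{theorem}\label{thm:unb}
Theorem \ref{thm:sharp} (b) and Theorem \ref{thm:off} remain valid for
unbounded self-adjoint $A$ and bounded $V$.
\end{theorem}
\begin{proof}
Fix $\la'\in\sigma$ and $\la''\in\Sigma$. On $\spec(A)$ define
$\chi_n(\la)=\la$ for $|\la|\le n$. For $|\la|>n$, let $\chi_n(\la)$ be $\la'$
if $\la\in\sigma$ and $\la''$ if $\la\in\Sigma$. The operator $A_n=\chi_n(A)$
is bounded, its spectrum lies in $\sigma\cup\Sigma$, and $E_{A_n}(\sigma)=P$.
The two parts of its spectrum have at least the distance $d$. Moreover,
$A_nx\to Ax$ on the domain of $A$.

Let $\varepsilon<d/2$ be $\|V\|$ in the general case and the right-hand side
of \eqref{encl} in the off-diagonal case. This radius, like the bounds
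\eqref{sharp} and \eqref{off}, does not increase with $d$. Hence the spectra
of all $A_n+V$, and thus that of $A+V$, lie within the distance
$\varepsilon$ from $\sigma\cup\Sigma$. Choose a bounded continuous $g$ which
equals $1$ within the distance $\varepsilon$ from $\sigma$ and $0$ within the
distance $\varepsilon$ from $\Sigma$. Then $Q_n=g(A_n+V)$ is the perturbed
projection for $A_n$, and $Q_n\to Q$ strongly. It follows that
$\|P-Q\|\le\liminf\|P-Q_n\|$.
\end{proof}

\subsection{Semidefinite and relative perturbations}

Assume $\alpha I\le V\le\beta I$ with $\beta-\alpha<d$. Applying
\eqref{sharp} to $V-\frac12(\alpha+\beta)I$ gives
\[\arcsin\big\|P-E_{A+V}\big(\sigma+[\alpha,\beta]\big)\big\|
 \le\frac{\pi}{4}\,\frac{\beta-\alpha}{d}.\]
For $V\ge0$ this covers the whole range $\|V\|<d$, whereas the bound in
\cite{s19} requires $\|V\|<0.9096\ldots\,d$.

Next let $A$ be positive definite, and let $-\eta A\le V\le\eta A$ with
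\[0\le\eta<\gamma,\qquad
 \gamma=\min\big\{|\la-\mu|/(\la+\mu):\la\in\sigma,\ \mu\in\Sigma\big\}.\]
Form $\CC$ from the harmonic means $c=2ab/(a+b)$ of the separating gaps
$(a,b)$. Then $c/a-1=1-c/b\ge\gamma$, so that $|\la-c|\ge\gamma\la$ on
$\spec(A)$ and $D\ge\gamma A$. By Theorem \ref{thm:ratio}, the spectrum of
$A+V$ avoids $\CC$, and its spectral subspace for the intervals of
$\R\setminus\CC$ that meet $\sigma$ forms an angle of at most
$\arctan(\eta/\gamma)$ with the range of $P$. This bound is independent of
the absolute gap $d$ and of the condition number of $A$.

\subsection{Ritz subspaces}

Let $A$ be a Hermitian matrix, and let $Y$ have orthonormal columns. Set
$H=Y^*AY$ and $R=AY-YH$. The matrix $B=A-RY^*-YR^*$ fulfills $BY=YH$ and
$\|A-B\|=\|R\|$. If the Ritz values $\spec(H)$ have the distance $\delta>0$
from a set $S$ of unwanted eigenvalues, then \eqref{arcsin} yields
\[\arcsin\|E_A(S)Y\|\le\pi\|R\|/(2\delta).\]
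The Ritz values and $S$ may interlace arbitrarily. The bound is nontrivial
for $\|R\|<\delta$, while \eqref{bdm} requires $\|R\|<2\delta/\pi$.

\subsection{Eigenvalues of normal matrices}

The eigenvalues of two normal matrices $A,B$ can be paired within the
distance $c\|A-B\|$ for a universal constant $c$ \cite{bdm}. The best upper
bounds known to us are $c<2.91$ by Bhatia, Davis and Koosis \cite{bdk} and
$c<2.904$ by H\"ormander and Bernhardsson \cite{hb}, and $c=1$ is impossible
\cite{ho}. Inserting the spherical constraint from the proof of Theorem
\ref{thm:sin} into the argument of \cite{bdk} gives a smaller constant.

\begin{theorem}\label{thm:normal}
The eigenvalues $\la_j$ and $\mu_j$ of two normal $n\times n$ matrices $A$
and $B$ can be ordered such that $|\la_j-\mu_j|\le1.92\,\|A-B\|$ for all $j$.
\end{theorem}
\noindent\textit{Proof.} $\to$ Subsection \ref{pr6}.

\section{Examples}

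Both examples can be evaluated in closed form.

\subsection{Example 1}\label{ss:ex1}

We use the extremal function of Bohr's inequality; cf.~\cite{mc} for the
sharpness of \eqref{bdm}. Let $A=-i\,d/dt$ on $L^2(\R/2\pi\Z)$, with
$\sigma=2\Z$, $\Sigma=2\Z+1$ and $d=1$. Then $J=2P-I$ is the translation by
$\pi$. For $0<\varepsilon<\sqrt3/2$, let $w$ be the $2\pi$-periodic function
with
\[w(t)=\varepsilon\,(\pi/2-|t|)\quad\mbox{for}\quad|t|\le\pi,\]
and let $V$ be the multiplication by $w'$. We have $\|V\|=\varepsilon$, and
$V$ is off-diagonal because $w(t+\pi)=-w(t)$. From $A+V=e^{-iw}Ae^{iw}$ we
obtain
\[2Q-I=e^{-iw}Je^{iw}=e^{-2iw}J,\qquad
 \|P-Q\|=\tfrac12\max_t\big|1-e^{-2iw(t)}\big|=\sin(\pi\varepsilon/2).\]
Thus $\theta=\pi\varepsilon/2$, and \eqref{sharp} is attained for every
$\varepsilon<1/2$.

Compressing to the Fourier modes $-n,\ldots,n$ gives the Hermitian matrices
\[A_n=\diag(-n,\ldots,n),\qquad
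 (V_n)_{jk}=\begin{cases}
 2i\varepsilon/(\pi(j-k))&\mbox{for odd }j-k,\\
 0&\mbox{otherwise},\end{cases}\]
where $V_n$ is off-diagonal and $\|V_n\|\le\varepsilon$. Extend them by zero
to $L^2$. Then $A_nx\to Ax$ and $(A_n+V_n)x\to(A+V)x$ on the domain of $A$.
As in Theorem \ref{thm:unb}, the projections converge strongly, so the
angles fulfill $\liminf\theta_n\ge\pi\varepsilon/2$. Hence, for each
$\varepsilon<1/2$, the supremum of $\theta$ over all Hermitian matrices with
$\|V\|\le\varepsilon d$ equals $\pi\varepsilon/2$. Since \eqref{sharp} was
deduced from \eqref{arcsin} without changing the constant, \eqref{arcsin} is
likewise sharp for every ratio $\|A-B\|/\delta<1$.

\subsection{Example 2}\label{ss:ex2}

At the two thresholds the gaps can close. For $A=\diag(0,1)$, $\sigma=\{0\}$
and $V=\diag(\frac12,-\frac12)$, we get $A+V=\frac12I$. For the off-diagonal
case we follow \cite{kmm2} and take
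\[A=\diag\big(-\tfrac32,-\tfrac12,\tfrac12,\tfrac32\big),\qquad
 \sigma=\big\{-\tfrac32,\tfrac12\big\},\qquad
 V=\frac{\sqrt3}{2}
 \begin{pmatrix}0&1&0&0\\1&0&0&0\\0&0&0&1\\0&0&1&0\end{pmatrix}.\]
Then $A+V$ has the eigenvalues $-2,0,0,2$. In both cases $d=1$, $Q=0$ and
$\theta=\pi/2$.

\section*{Conclusions}

The subspace perturbation problem has an affirmative answer for general and
for off-diagonal perturbations, in each case up to the threshold at which a
gap can close. The losses of stepwise angle bounds are avoided by two
principles resembling those of \cite{zkn}: a distance ratio is propagated in place of
the angle, and partial problems with wider gaps are treated separately. A
count of sign changes then identifies $\pi\|V\|/(2d)$ as the exact
worst-case angle for $\|V\|<d/2$.

Two constants are not determined here. For off-diagonal perturbations with
$d/2\le\|V\|<\sqrt3\,d/2$, we only show that the worst-case angle lies between
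$\pi\|V\|/(2d)$ and the bound \eqref{off}. We also do not claim that the
constant in Theorem \ref{thm:normal} is optimal.

\section{Appendix}

\subsection{Proof of Lemma \ref{lm:inv}}\label{pr1}

(a) The operator $JK$ is unitary. Hence $\|J-K\|=\|I-JK\|$ is the maximum of
$|1-\zeta|=2\sin(|\arg\zeta|/2)$ over $\zeta\in\spec(JK)$.

(b) By (a) and $2\vartheta(J,K)\le\pi/2$, the operator $JK-KJ=JK-(JK)^*$ has
the norm $2\sin2\vartheta(J,K)$. It also equals $2(PKP^\perp-P^\perp KP)$,
whose norm is $2\|P^\perp KP\|$.

(c) By definition, $2\vartheta(J,K)$ is the supremum of $\angle(Jx,Kx)$ over
unit vectors $x$. The claim follows from
\[\angle(J^+J^-x,K^+K^-x)
 \le\angle(J^+J^-x,J^+K^-x)+\angle(J^+K^-x,K^+K^-x),\]
where the first term on the right equals $\angle(J^-x,K^-x)$.
\hfill$\Box$

\subsection{Proof of Lemma \ref{lm:sector}}\label{pr2}

Let $J=\sign C$ and $F=|C|^{-1/2}(N-C)|C|^{-1/2}$. Then $\|F\|\le\tau$, and
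\[JN=|C|^{1/2}(I+JF)|C|^{1/2}.\]
Thus $N$ is invertible. The numerical range of $I+JF$ lies in the disk with
center $1$ and radius $\tau$. Therefore all numbers $\langle JNx,x\rangle$
lie in the closed sector
$\Gamma=\{re^{i\omega}:r\ge0,\ |\omega|\le\arcsin\tau\}$.

Let $K=\sign N$ and $U=JK$, so that $JN=U|N|$. For $\zeta\in\spec(U)$ there
are unit vectors $x_n$ with $U^*x_n-\overline{\zeta}x_n\to0$. Then
\[\langle JNx_n,x_n\rangle=\langle|N|x_n,U^*x_n\rangle
 =\zeta\,\langle|N|x_n,x_n\rangle+o(1).\]
The positive numbers $\langle|N|x_n,x_n\rangle$ are bounded away from zero.
Dividing by them shows $\zeta\in\Gamma$, and Lemma \ref{lm:inv} (a) completes
the proof.
\hfill$\Box$

\subsection{Proof of Lemma \ref{lm:ratio}}\label{pr3}

The function $m$ is bounded at infinity and has simple poles at the points
$c_k$ with odd $k$. Its partial fraction decomposition reads
\[m(z)=m(\infty)+\sum_{k\ \mathrm{odd}}\frac{r_k}{c_k-z},\qquad
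 r_k=\prod_{j\ne k}(c_j-c_k)^{(-1)^j}.\]
Each $r_k$ has $k-1$ negative factors and is thus positive.

(a) This representation gives
\[\frac{d}{dt}\,m(B_t)=\sum_{k\ \mathrm{odd}}r_k\,
 (c_kI-B_t)^{-1}(B_1-B_0)(c_kI-B_t)^{-1}\ge0,\]
and we integrate over $[0,1]$.

(b) The interval $[\la-b,\la+b]$ avoids $\CC$, so $m$ is increasing and of
constant sign on it. Consider on this interval
\[\frac{m'(z)}{m(z)}=\sum_{j=1}^{\nu}\frac{(-1)^j}{z-c_j}.\]
The terms with $c_j<\la$ alternate in sign, and their moduli decrease with
the distance of $c_j$ from $\la$. If such terms are present, their sum is
thus at most $1/(z-c)$ in modulus, where $c$ is the nearest of these points.
Because $b\le\kappa(\la-c)$, we have
\[\int_{\la-b}^{\la+b}\frac{dz}{z-c}
 =\log\frac{\la-c+b}{\la-c-b}\le\log\frac{1+\kappa}{1-\kappa}.\]
The same bound holds for the terms with $c_j>\la$. Hence the quotient $q\ge1$
of the larger and the smaller of the numbers $|m(\la\pm b)|$ is at most
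$(1+\kappa)^2/(1-\kappa)^2$. This means
$(q-1)/(q+1)\le2\kappa/(1+\kappa^2)$, as claimed.
\hfill$\Box$

\subsection{Proof of Lemma \ref{lm:skip}}\label{pr4}

(a) Separating gaps have at least the length $d$. Thus there are finitely
many, and their midpoints have at least the distance $d/2$ from $\spec(A)$.
Between a point of $\sigma$ and a point of $\Sigma$ there is always a
separating gap: take a closest pair of points from the two sets in the
closed interval between them.

Consequently, each component of $\R\setminus\CC$ meets exactly one of the
sets $\sigma,\Sigma$, and neighboring components meet different sets. So there
is an $e\in\{\pm1\}$ such that $es_{\CC}$ equals $1$ on $\OO_{d/2}(\sigma)$ and
$-1$ on $\OO_{d/2}(\Sigma)$. Under the assumption on $\spec(A+V)$, we get
$es_{\CC}(A)=2P-I$ and $es_{\CC}(A+V)=2Q-I$. The common factor $e$ does not
affect $\vartheta$.

(b) Let $c\in\CC^-$ be the midpoint of a gap $(a,b)$ with $a\in\sigma$ and
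$b\in\Sigma$. Points of $\Sigma$ to the left of $c$ are at most $a-d$, and
points of $\sigma$ to the right of $c$ are at least $b+d$. Hence
\[\sigma\subset\big(-\infty,c-\tfrac d2\big]\cup\big[c+\tfrac{3d}2,\infty\big),
 \qquad
 \Sigma\subset\big(-\infty,c-\tfrac{3d}2\big]\cup\big[c+\tfrac d2,\infty\big).\]
The operator $A^-$ is the function of $A$ that moves $\sigma$ to the left and
$\Sigma$ to the right by $d/2$. Every spectral point thereby stays on its
side of $c$ and ends up with at least the distance $d$ from $c$. This proves
both statements for $A^-$ and $\CC^-$. Interchanging $\sigma$ and $\Sigma$
gives them for $A^+$ and $\CC^+$.
\hfill$\Box$

\subsection{Proof of Lemma \ref{lm:bohr}}\label{pr5}

Suppose that the bound fails. Then we can choose $L'>L$ such that
$a=\pi L'/(2n)$ is less than $\varphi(0)$, and in particular less than $\pi/2$.
Let $\psi$ be the $(2\pi/n)$-periodic function with
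\[\psi(t)=a-L'|t|\quad\mbox{for}\quad|t|\le\pi/n.\]
It takes values in $[-a,a]$ and fulfills $\psi(t+\pi/n)=-\psi(t)$. Thus
$\sin\psi$ has the period $2\pi/n$ and mean zero. It follows that
$g=\sin\varphi-\sin\psi$ is orthogonal to all trigonometric polynomials of
degree less than $n$.

The sine is strictly increasing on $[-\pi/2,\pi/2]$, so $g$ and
$\varphi-\psi$ have the same sign everywhere. For $|t|\le\pi/n$ we have
$\varphi(t)\ge\varphi(0)-L|t|>\psi(t)$. On each of the other $2n-2$ intervals
$[j\pi/n,(j+1)\pi/n]$ of a period, $\psi$ is linear with slope $\pm L'$, so
$\varphi-\psi$ is strictly monotone there. Therefore $g$ has at most $2n-2$
zeros in $[0,2\pi]$. Since $g(0)=g(2\pi)>0$, it changes sign at an even
number $2k\le2n-2$ of points $t_1,\ldots,t_{2k}\in(0,2\pi)$. The function
\[q(t)=\prod_{j=1}^{2k}\sin\frac{t-t_j}{2}\]
is a trigonometric polynomial of degree $k<n$. It is positive at $0$ and
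changes sign at the same points as $g$. Hence $\int_0^{2\pi}gq\,dt>0$, which
contradicts the orthogonality.
\hfill$\Box$

\subsection{Proof of Theorem \ref{thm:normal}}\label{pr6}

We may assume $\|A-B\|=1$. Set $\gamma=1.92$ and suppose that no such
ordering exists. As in \cite{bdm}, Hall's marriage theorem gives sets $S,T$
of eigenvalues of $A,B$ with $\dist(S,T)>\gamma$ whose spectral subspaces
have dimensions adding up to more than $n$. Let $x$ be a unit vector in both
subspaces.

Denote by $A_\omega,B_\omega$ the Hermitian parts of $e^{i\omega}A$ and
$e^{i\omega}B$. The curve $z_\omega(r)=e^{-irA_\omega}e^{irB_\omega}x$ starts at
$x$ and moves on the unit sphere with speed at most $1$. Since
$\re\langle z_\omega',z_\omega\rangle=0$, we have for $r\ge0$
\[|\re\langle z_\omega'(r),x\rangle|\le\sin\angle(z_\omega(r),x)
 \le\sin\min\{r,\pi/2\}.\]
Let $h(r)$ be the mean of $\re\langle z_\omega(r),x\rangle$ over
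$\omega\in[0,2\pi]$. Then $|h'(r)|$ obeys the same bound. Expanding $x$ in
eigenvectors of $A$ and of $B$ gives a finite sum
\[h(r)=\sum_ka_k\,\mathsf{J}_0(\rho_kr),\qquad \sum_ka_k=1,\qquad
 \rho_k>\gamma,\]
where $\mathsf{J}_\nu$ denotes the Bessel function and the $\rho_k$ are the
distances between points of $S$ and $T$.

We use the kernel from \cite{bdk},
\[G(t)=\frac{\pi}{2}\int_0^1\cos\frac{\pi u}{2}\,\cos(ut)\,du
 =\frac{\pi}{4}\Big(\frac{\cos t}{\pi/2-t}+\frac{\cos t}{\pi/2+t}\Big).\]
The first form and $\cos(ut)\ge1-u^2t^2/2$ give
$G(t)\ge1-(\frac12-\frac4{\pi^2})t^2$. By the second form, the integrals of
$|G|$ over $(0,\pi/2)$ and over $(\pi/2,\infty)$ both equal
$\frac\pi4\Si(\pi)$, where $\Si$ is the sine integral.

For $0\le a<\rho$ it holds that
$\int_0^\infty\cos(ar)\,\mathsf{J}_1(\rho r)\,dr=1/\rho$
\cite[Section 13.42]{w}. The asymptotics of $\mathsf{J}_1$ show that this
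convergence is uniform for $0\le a\le\gamma<\rho$. Together with
$\mathsf{J}_0'=-\mathsf{J}_1$ and $G(0)=1$, we obtain
\begin{align*}
 1&=-\int_0^\infty G(\gamma r)\,h'(r)\,dr
 \le\int_0^\infty|G(\gamma r)|\,dr
  -\int_0^{\pi/2}|G(\gamma r)|\,(1-\sin r)\,dr\\
 &\le\frac{\pi\Si(\pi)}{2\gamma}-\Big(\frac\pi2-1\Big)
  +\gamma^2\Big(\frac12-\frac4{\pi^2}\Big)\Big(\frac{\pi^3}{24}-\pi+2\Big).
\end{align*}
With $\Si(\pi)<1.852$, the last expression is less than
$1.5152-0.5707+0.0525=0.997$. This is a contradiction.
\hfill$\Box$

\end{document}
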